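# Integral Menger curvature at the scale-invariant exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the compact sets without holes in $\mathbb R^n$ whose $m$-dimensional integral Menger curvature $\mathcal M_p$ is finite, for every $p\ge m(m+2)$. They are exactly the closed embedded manifolds with local bi-Lipschitz parametrizations of class $W^{2-m(m+1)/p,\,p}$. No rectifiability, density bound or finiteness of area is assumed. For surfaces in $\mathbb R^3$ this extends the regularity theory of Strzelecki and von der Mosel from $p>8$ to $p\ge8$, which is the largest possible range. The endpoint case answers a question of G. C. David and Vellis. For the scale-invariant energy we also prove a sharp lower area bound at all scales, a compactness theorem, and the existence of an absolute minimizer.

## 1 Introduction

Let $1\le m<n$, and let $T=(x_0,\dots,x_{m+1})$ be a simplex in $\mathbb R^n$ with $(m+1)$-dimensional volume $V(T)$ and total face area $A(T)$. Two substitutes for the Menger curvature of a triangle are

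$$
\mathcal K(T)=\frac{V(T)}{A(T)(\operatorname{diam}T)^2}\qquad\text{and}\qquad \mathcal K(T)=\frac{V(T)}{(\operatorname{diam}T)^{m+2}},
$$

both set to zero on degenerate simplices. The first was introduced for $m=2$, $n=3$ by P. Strzelecki and H. von der Mosel [18]. The second is S. Kolasiński's variant [12] of a curvature of G. Lerman and J. T. Whitehouse [14]. Everything below holds for either choice. The *integral Menger curvature* of a Borel set $\Sigma$ is

$$
\mathcal M_p(\Sigma)=\int_\Sigma\cdots\int_\Sigma\mathcal K(x_0,\dots,x_{m+1})^p\,d\mathcal H^m(x_{m+1})\cdots d\mathcal H^m(x_0).
$$

It is invariant under dilations exactly when $p$ equals

$$p_*:=m(m+2).$$

The range $p>p_*$ is well understood. By the main theorem of [18], a closed Lipschitz surface in $\mathbb R^3$ with finite $\mathcal M_p$, $p>8$, is of class $C^{1,1-8/p}$. Kolasiński [12] extended this to all dimensions, for sets that satisfy a lower density bound and a quantitative restriction on holes. S. Blatt and Kolasiński [3] identified the $C^1$ manifolds of finite energy as local graphs of class $W^{2-m(m+1)/p,p}$. Compactness and isotopy finiteness are proved in [13]. Recently G. C. David and V. Vellis [6] obtained $C^{1,\alpha}$ regularity for linearly locally contractible topological manifolds.

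These results rely on a power decay of flatness, which is lost at $p=p_*$. For that exponent [18] gives a positive lower bound for $\mathcal M_8$, and for curves the classical energy $\mathcal M_3$ is known to exclude self-intersections [20]. Self-avoidance for scale-invariant energies that involve tangent planes was proved by B. Käfer [10] and by Käfer and von der Mosel [11]. David and Vellis [6, §1.1] raise the following question.

> *Must a compact, linearly locally contractible $m$-manifold with finite $\mathcal M_{p_*}$ have local quasisymmetric, or even bi-Lipschitz, parametrizations?*

We show that it has bi-Lipschitz parametrizations, and that neither the contractibility nor the manifold structure has to be assumed.

Some hypothesis is necessary, because passing to a subset lowers the energy. We work in the class $\mathscr A$ of compact sets that have *no holes*: locally, every ball that meets the set contains a cycle linked with it (Definition 2.1). The condition is purely topological. It holds for all closed topological submanifolds, for their finite unions, and for the admissible surfaces of [18].

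**Theorem 1.1 (The energy space).** *Let $p\ge p_*$ and $s=1-m(m+1)/p$. For a nonempty compact set $\Sigma\subset\mathbb R^n$ the following are equivalent.*

*(a) $\Sigma\in\mathscr A$ and $\mathcal M_p(\Sigma)<\infty$.*

*(b) $\Sigma$ is covered by relatively open sets $F(\mathbb D)$, where $\mathbb D\subset\mathbb R^m$ is an open ball and $F:\mathbb D\to\mathbb R^n$ is a bi-Lipschitz map of class $W^{1+s,p}$.*

Thus the closed surfaces with finite $\mathcal M_8$ are the embedded surfaces with bi-Lipschitz parametrizations in $W^{5/4,8}$. For $p>p_*$, Morrey's embedding turns (b) into $C^{1,1-p_*/p}$ regularity, now for the whole class $\mathscr A$.

The theorem is sharp in two ways (Appendix A). For $p<p_*$, a set in $\mathscr A$ with finite energy need not be a manifold. For $p=p_*$, it need not have a tangent plane at every point.

The parametrizations come from one map of the ambient space, and their size is governed by the scale at which the energy concentrates.

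**Theorem 1.2 (Ambient straightening).** *For $p\ge p_*$ there are $\varepsilon_0,\kappa,C>0$, depending only on $n$ and $p$, with the following property. Let $\Sigma\in\mathscr A$ have finite energy, let $0<\varepsilon\le\varepsilon_0$, and let $R>0$ satisfy*

$$
R^{p-p_*}\mathcal M_p(\Sigma\cap B(x,R))\le\varepsilon\quad\text{for all }x\in\Sigma.\tag{1.1}
$$

*Then $\Sigma=\Psi(\Sigma_0)$, where $\Sigma_0$ is a smooth closed submanifold and $\Psi$ is a $(1+C\varepsilon^\kappa)$-bi-Lipschitz homeomorphism of $\mathbb R^n$ with $|\Psi-\mathrm{id}|\le C\varepsilon^\kappa R$. In each ball $B(x,R/100)$, $x\in\Sigma$, the manifold $\Sigma_0$ is the graph of a function $u$ with $|Du|+R|D^2u|\le C\varepsilon^\kappa$.*

Condition (1.1) holds for all sufficiently small $R$. For $p>p_*$ one may take $R=(\varepsilon/\mathcal M_p(\Sigma))^{1/(p-p_*)}$, the length scale found in [18].

At $p=p_*$ the uniform Ahlfors regularity of [18] has a counterpart that holds up to the diameter.

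**Theorem 1.3 (Lower area bound at all scales).** *There is $c=c(n)>0$ such that every connected $\Sigma\in\mathscr A$ with $E=\mathcal M_{p_*}(\Sigma)<\infty$ satisfies $E\ge c$ and*

$$
\mathcal H^m(\Sigma\cap B(x,r))\ge c\,E^{1-m}r^m\quad\text{for }x\in\Sigma,\ 0<r\le\operatorname{diam}\Sigma .
$$

The power of $E$ is optimal. For surfaces we get $(\operatorname{diam}\Sigma)^2\le C\mathcal M_8(\Sigma)\mathcal H^2(\Sigma)$, the analogue of L. Simon's inequality for the Willmore energy [16].

**Theorem 1.4 (Compactness, and the best Fenchel constant).** *Let $\Sigma_j\in\mathscr A$ be connected sets of diameter $1$ that contain the origin and have bounded $\mathcal M_{p_*}$. Then a subsequence converges in Hausdorff distance to some $\Sigma\in\mathscr A$ with $\mathcal M_{p_*}(\Sigma)\le\liminf_j\mathcal M_{p_*}(\Sigma_j)$. Consequently $\inf_{\mathscr A}\mathcal M_{p_*}$ is attained by a closed connected manifold as in Theorem 1.1(b).*

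We do not identify the minimizer, and we do not claim that the topological type survives in the limit. For $C^1$ curves and the classical integrand, A. Dohmen and S. Scholtes [7] have shown that circles are optimal.

The proof has two main steps. In Section 3 we show that small energy forces flatness on both sides, with no density assumption. As in [19], linking is what rules out holes. We use the linking of *random* simplices, which is insensitive to pieces of small measure.

In Section 4 we prove a bi-Lipschitz form of Reifenberg's theorem [15]. The criteria of T. Toro [22] and of G. David and Toro [5] need square summability of the flatness numbers over the scales at each point. This can fail when $\mathcal M_{p_*}$ is finite (Example A.2). Small oscillation of the normal alone does not give uniform bi-Lipschitz bounds either [9]. We use instead that the flatness in a ball is bounded by a power of a superadditive quantity. Each step of Reifenberg's construction is made exactly isometric at the points where that quantity concentrates. The bookkeeping resembles the heavy path decomposition of a tree [17]. Two-dimensional precedents for bi-Lipschitz bounds under critical integrability are Toro's theorem on $W^{2,2}$ graphs [21] and the work of M. Bonk, J. Heinonen and E. Saksman [4].

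Theorems 1.1 and 1.2 are proved in Section 5, and Theorems 1.3 and 1.4 in Section 6.

## 2 Notation. Sets without holes

### 2.1 Basic notation

We write $B(x,r)$ for closed balls and $U_t(X)$ for the closed $t$-neighbourhood of a set $X$. A *plane* is an affine $m$-plane, and $\pi_P$ is the orthogonal projection onto the plane $P$. We put $q=n-m$, let $\mu$ be the restriction of $\mathcal H^m$ to $\Sigma$, and let $\omega_m$ be the volume of the unit $m$-ball. Throughout, $p\ge p_*$. Constants $c,C$ depend only on $n$ and $p$ unless stated otherwise.

For $x\in\Sigma$, with minima over the planes $P$ through $x$, set

$$
\beta(x,r)=\frac1r\min_P\sup_{\Sigma\cap B(x,r)}\operatorname{dist}(\cdot,P),
$$

$$
\theta(x,r)=\frac1r\min_P\max\Big\{\sup_{\Sigma\cap B(x,r)}\operatorname{dist}(\cdot,P),\ \sup_{P\cap B(x,r)}\operatorname{dist}(\cdot,\Sigma)\Big\}.
$$

Let $P(x,r)$ be a plane that realizes $\beta(x,r)$. Translating a plane shows that

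$$
r\beta(x,r)\le2r'\beta(x',r')\quad\text{if }x,x'\in\Sigma\text{ and }B(x,r)\subset B(x',r').\tag{2.1}
$$

For $0<s<1$, a Lipschitz map $F$ on a ball $\mathbb D\subset\mathbb R^m$ belongs to $W^{1+s,p}$ if

$$
[DF]_{s,p}^p=\int_{\mathbb D}\int_{\mathbb D}\frac{|DF(\xi)-DF(\xi')|^p}{|\xi-\xi'|^{m+sp}}\,d\xi\,d\xi'<\infty .
$$

### 2.2 The admissible class

Homology is reduced singular homology.

**Definition 2.1.** A compact set $\Sigma$ *has no holes in* an open set $\Omega$ if every open ball $B\subset\Omega$ that meets $\Sigma$ contains a $(q-1)$-cycle, with coefficients in $\mathbb Z$ or $\mathbb Z_2$, that misses $\Sigma$ and does not bound in $\Omega\setminus\Sigma$. The class $\mathscr A$ consists of the nonempty compact sets that have no holes in some neighbourhood of each of their points.

**Example 2.2 (Manifolds).** A closed topological $m$-dimensional submanifold $\Sigma$, even a wild one, has no holes in $\mathbb R^n$. Indeed, Alexander and Poincaré duality over $\mathbb Z_2$ identify the map $\tilde H_{q-1}(B\setminus\Sigma)\to\tilde H_{q-1}(\mathbb R^n\setminus\Sigma)$ with the nonzero map $H_0(\Sigma\cap B)\to H_0(\Sigma)$.

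Finite unions of such manifolds also have no holes. Every open ball that meets the union contains a smaller one in which the union is nonempty and agrees with one of its members.

**Example 2.3 (Boundaries).** Let $q=1$ and $\Sigma=\partial U$ with $U$ bounded and open. If every point of $\Sigma$ is also a limit of points outside $\overline U$, then $\Sigma$ has no holes in $\mathbb R^n$. This covers all admissible surfaces of [18, Definition 2.4].

### 2.3 The energy and two elementary estimates

The integrand $\mathcal K$ is lower semicontinuous. By Fatou's lemma so are the inner integrals in $\mathcal M_p$. Hence the iterated integral is defined even if $\mu$ is not $\sigma$-finite.

For every plane $P$,

$$
c\,\frac{|(x_1-x_0)\wedge\dots\wedge(x_{m+1}-x_0)|}{(\operatorname{diam}T)^{m+2}}\le\mathcal K(T)\le C\,\frac{\max_i\operatorname{dist}(x_i,P)}{(\operatorname{diam}T)^2}.\tag{2.2}
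$$

The lower bound is clear. For the upper bound, note that $\mathcal K(T)\le Ch/(\operatorname{diam}T)^2$, where $h$ is the least height of $T$. The points $\pi_Px_i$ satisfy a relation $\sum t_i\pi_Px_i=0$ with $\sum t_i=0$ and $\max|t_i|=1$. Hence $h\le|\sum t_ix_i|\le(m+2)\max_i\operatorname{dist}(x_i,P)$.

The set function $X\mapsto\mathcal M_p(\Sigma\cap X)$ is monotone, and superadditive on disjoint Borel sets. It is bounded above by the measure $\Lambda$ obtained by restricting only the outermost integration to $X$. If $\mathcal M_p(\Sigma)<\infty$, then $\Lambda$ is finite and has no atoms, so (1.1) holds for small $R$. The scale-invariant quantity

$$
\mathcal E(x,r)=r^{p-p_*}\mathcal M_p(\Sigma\cap B(x,r))
$$

is monotone under inclusion of balls.

We say that $B(x,r)$ is *$\tau$-concentrated near* a plane $P$ if

$$\mu\big(B(x,r)\setminus U_{\tau r}(P)\big)\le\tau r^m.$$

**Lemma 2.4.** *Let $N=m+2+(m+1)p$. There is $c_1>0$ such that, if $\mathcal E(x,r)<c_1\tau^N$, then $B(x,r)$ is $\tau$-concentrated near some plane.*

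*Proof.* Scale to $r=1$ and suppose that no such plane exists. Then $\mu(B(x,1))>\tau$. Moreover, given $x_0,\dots,x_{i-1}$ with $i\le m+1$, the points $x_i\in B(x,1)$ at distance more than $\tau$ from their affine hull have $\mu$-measure greater than $\tau$. For simplices chosen in this way, (2.2) gives $\mathcal K\ge c\tau^{m+1}$. Hence $\mathcal E(x,1)\ge c^p\tau^N$. ∎

## 3 From small energy to two-sided flatness

This section proves the following local statement.

**Theorem 3.1 (Small energy implies flatness and linking).** *There are $\varepsilon_1,\kappa,C_1>0$ with $C_1\varepsilon_1^\kappa\le1/10$ and the following property. Let $\Sigma$ have no holes in $\Omega$. Let $x\in\Sigma$, $B(x,20r)\subset\Omega$ and $\mathcal E(x,20r)\le\varepsilon$, where $0<\varepsilon\le\varepsilon_1$. Put $\delta=C_1\varepsilon^\kappa$. Then there is a plane $P$ through $x$ such that*

*(i) $\Sigma\cap B(x,2r)\subset U_{\delta r}(P)$;*

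*(ii) for each $w\in P\cap B(x,r)$, the sphere $S_w=\{w+v:v\perp P,\ |v|=2\delta r\}$ does not bound over $\mathbb Z$ in $\Omega\setminus\Sigma$.*

*In particular,*

$$
\theta(x,r)\le\delta\qquad\text{and}\qquad\mu\big(B(x,(1+\delta)r)\big)\ge\omega_mr^m.\tag{3.1}
$$

The estimates (3.1) follow from (i) and (ii). The flat disc bounded by $S_w$ must meet $\Sigma$, and it does so within distance $\delta r$ of $w$. So the projection of $\Sigma\cap B(x,(1+\delta)r)$ covers $P\cap B(x,r)$.

### 3.1 Random simplices

Call a $q$-simplex $[y_0,\dots,y_q]\subset\Omega$, possibly degenerate, *free* if its boundary misses $\Sigma$ and bounds over $\mathbb Z$ in $\Omega\setminus\Sigma$. This is an open condition on the vertices. A simplex that misses $\Sigma$ is free.

A *random simplex in a ball* has independent vertices, uniformly distributed in that ball. Let $\gamma>0$ be the probability that it meets a given plane through the centre. Fix a periodic triangulation of $\mathbb R^n$, and let $d_n$ bound the number of its $q$-simplices that meet a given one. Put

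$$
\eta=\min\Big\{\frac\gamma2,\ \frac{2^{-n(q+1)}}{4d_n}\Big\}.
$$

A ball contained in $\Omega$ is *charged* if a random simplex in it fails to be free with probability at least $\eta$.

**Lemma 3.2.** *Let $y_0,\dots,y_q$ be independent, each uniformly distributed in some ball of radius at least $r$ contained in $B(x,10r)$. For every $\sigma$-compact set $X$, every plane $P$ and every $\tau>0$,*

$$
\operatorname{Prob}\big([y_0,\dots,y_q]\text{ meets }X\big)\le Cr^{-m}\mathcal H^m(X),
$$

$$
\operatorname{Prob}\big([y_0,\dots,y_{q-1}]\text{ meets }U_{\tau r}(P)\big)\le C\tau .
$$

*Proof.* Scale to $r=1$, so that the joint density is bounded. Fix the differences $y_i-y_0$ and integrate first over $y_0\in B(x,10)$.

For the first estimate, let $W$ be an $m$-dimensional subspace orthogonal to the $q$ differences. The event forces $\pi_Wy_0\in\pi_WX$, and $\mathcal H^m(\pi_WX)\le\mathcal H^m(X)$.

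For the second, let $e$ be a unit vector orthogonal to $P$ and to the $q-1$ differences involved. The event confines $y_0\cdot e$ to an interval of length $2\tau$. ∎

A simplex that is not free meets $\Sigma$. Hence

$$
\mu(B(y,\rho))\ge c_0\rho^m\quad\text{if }B(y,\rho)\text{ is charged.}\tag{3.2}
$$

### 3.2 Finding and enlarging charged balls

We use the Lovász local lemma [1, Chapter 5] in the following form. Suppose that each of finitely many events has probability at most $1/(4d)$ and is independent of the family formed by all but at most $d$ of the others. Then with positive probability none of them occurs.

**Lemma 3.3 (Existence).** *Every open ball $B\subset\Omega$ that meets $\Sigma$ contains a charged ball.*

*Proof.* Let $z$ be a cycle as in Definition 2.1, and let $B'\subset B$ be a closed ball that contains it. Choose $r$ so that $3r$ is smaller than both $\operatorname{dist}(B',\partial B)$ and the distance from $z$ to $\Sigma$. Scale the triangulation so that its simplices have diameter at most $r$.

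Let $L_0\subset L$ be the subcomplexes generated by the simplices that meet $z$ and $B'$, respectively. Then $z$ is homologous in $L_0$ to a simplicial cycle $z'$. Since $z$ bounds in $B'$, we have $z'=\partial\Gamma$ for a simplicial chain $\Gamma$ of $L$.

Move each vertex $v$ of $L$ independently to a uniformly distributed point of $B(v,r)$, and extend affinely to a map $f$ on $L$. As $|f-\mathrm{id}|\le r$, the cycle $f_*z'$ is homologous to $z$ in $B\setminus\Sigma$.

Suppose that none of the balls $B(v,2r)\subset B$ is charged. Compare the image of a $q$-simplex of $L$ having a vertex $v$ with a random simplex in $B(v,2r)$. This shows that the image fails to be free with probability at most $2^{n(q+1)}\eta\le1/(4d_n)$. That event is independent of the events for the simplices that share no vertex with it. By the local lemma there is an $f$ for which all these images are free. Then $f_*z'=\partial f_*\Gamma$ bounds in $\Omega\setminus\Sigma$, a contradiction. ∎

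**Lemma 3.4 (Growth).** *There is $\tau_0>0$ with the following property. Suppose that $B(x,r)$ is charged and that $B(x,10r)\subset\Omega$ is $\tau_0$-concentrated near a plane $P$. Then there is $y\in B(x,r)$ such that $B(y,\lambda r)$ is charged for every $\lambda\in[3,9]$.*

*Proof.* Put $U=U_{10\tau_0r}(P)$ and $X=\Sigma\cap B(x,10r)\setminus U$. Call a family of between $q+1$ and $2q+2$ points of $B(x,10r)$ *generic* if the $q$-simplices it spans miss $X$ and the $(q-1)$-simplices it spans miss $U$. For random points as in Lemma 3.2 this fails with probability at most $C\tau_0$. We fix $\tau_0$ so that $C\tau_0<\eta\gamma/2$.

**Step 1. In a generic family, every $q$-simplex that misses $P$ is free.** Project along $P$ onto $\mathbb R^q$, so that $P$ goes to the origin. The point of the projected simplex nearest to the origin lies on the image of a $(q-1)$-face. So the simplex misses $U$. It also misses $X$, and hence $\Sigma$.

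**Step 2. In a generic family, the $q$-simplices that meet $P$ are either all free or all not free.** Let $\Delta$ be the abstract simplex on the given points, mapped affinely to $\mathbb R^n$. Let $\Pi\subset\Delta$ be the preimage of $P$. It is the intersection of $\Delta$ with an affine subspace of codimension at most $q$ that misses all faces of dimension less than $q$. This subspace is therefore transversal, of codimension $q$, to every face that it meets.

So the vertices of the convex polytope $\Pi$ correspond to the $q$-simplices that meet $P$, and its edges to the $(q+1)$-simplices that meet $P$. Such a $(q+1)$-simplex has exactly two $q$-faces that meet $P$. Its other $q$-faces are free by Step 1. All $(q-1)$-faces miss $\Sigma$. Since $\partial\partial=0$, the boundaries of the two crossing faces are homologous in $\Omega\setminus\Sigma$, up to sign. The claim follows because the edge graph of a convex polytope is connected.

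**Step 3. Conclusion.** Let $\sigma$ be a random simplex in $B(x,r)$. With positive probability it is generic and not free. By Step 1, $P$ contains a point $y\in B(x,r)$.

Let $\sigma'$ be an independent random simplex in $B(y,\lambda r)\subset B(x,10r)$. Suppose that $\sigma$ is not free, while $\sigma'$ is free and meets $P$. By Steps 1 and 2, their $2q+2$ vertices are not generic. By independence,

$$
\eta\cdot\operatorname{Prob}(\sigma'\text{ is free and meets }P)\le\eta\gamma/2 .
$$

Since $\sigma'$ meets $P$ with probability $\gamma$, it fails to be free with probability at least $\gamma/2\ge\eta$. ∎

### 3.3 Proof of Theorem 3.1

If $\varepsilon_1$ is small, Lemma 2.4 shows that every ball contained in $B(x,20r)$ is $\tau_0$-concentrated near some plane.

**Step 1. Charged balls at all scales.** Let $z\in\Sigma\cap B(x,2r)$ and $0<\rho\le r$. We claim that there is a charged ball $B(y,\rho)$ with $|y-z|\le\rho$.

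Lemma 3.3 gives a charged ball $B(y_0,\rho_0)\subset B(z,\rho/3)$. Write $\rho=\lambda^J\rho_0$ with $J\ge1$ an integer and $\lambda\in[3,9]$, and put $\rho_i=\lambda^i\rho_0$. Lemma 3.4 yields, one after another, charged balls $B(y_i,\rho_i)$, $i\le J$, with $|y_{i+1}-y_i|\le\rho_i$. It applies at each stage, because $|y_i-z|\le\rho/3+\rho_i/2<\rho$, and so $B(y_i,10\rho_i)\subset B(z,5\rho)$ for $i<J$. This proves the claim. By (3.2),

$$
\mu(B(z,2\rho))\ge c_0\rho^m.\tag{3.3}
$$

**Step 2. Proof of (i).** Let $\tau=(2\varepsilon/c_1)^{1/N}$. The ball $B(x,20r)$ is $\tau$-concentrated near a plane $P'$. Take $\rho=20(2\tau/c_0)^{1/m}r$, which is at most $r$ if $\varepsilon_1$ is small. By (3.3), each ball $B(z,2\rho)$ with $z\in\Sigma\cap B(x,2r)$ has too much measure to miss $U_{20\tau r}(P')$. Hence $\operatorname{dist}(z,P')\le C\tau^{1/m}r$. Translating $P'$ to pass through $x$ gives (i), with $\kappa=1/(mN)$.

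**Step 3. Proof of (ii).** Step 1 gives a charged ball $B(y,r/2)\subset B(x,r)$. The boundary of a random simplex in it meets $U_{\delta r}(P)$ with probability at most $C\delta$, and $C\delta<\eta$ if $\varepsilon_1$ is small. So some simplex that is not free has its boundary in

$$G=B(x,2r)\setminus U_{\delta r}(P)\subset\Omega\setminus\Sigma.$$

The map $\tilde H_{q-1}(G;\mathbb Z)\to\tilde H_{q-1}(\Omega\setminus\Sigma;\mathbb Z)$ is therefore nonzero. The first group is infinite cyclic, and each $S_w$ generates it. ∎

**Remark 3.5.** Steps 1 and 3 use the energy only through the concentration of balls. They also apply if $\beta(z,\rho)\le\delta'$ for all $z\in\Sigma$ and $\rho\le40r$, with $\delta'$ small, and then give $\theta(x,r)\le2\delta'$. So a closed topological manifold with uniformly small $\beta$-numbers is Reifenberg flat. This is another question asked in the introduction of [6].

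## 4 Bi-Lipschitz parametrization without square summability

This section is independent of Menger curvature, and its constants depend only on $n$ and $\kappa$. Call a function $\nu$ from closed balls to $[0,\infty)$ *superadditive* if it is monotone and $\nu(B_1)+\nu(B_2)\le\nu(B)$ for all disjoint balls $B_1,B_2\subset B$.

**Theorem 4.1 (A Reifenberg theorem with superadditive control).** *For every $\kappa>0$ there are $\delta_0,C>0$ with the following property. Let $\Sigma$ be compact, $\nu$ superadditive and $0<\delta\le\delta_0$. Suppose that*

$$
\theta(x,r)\le\nu\big(B(x,20r)\big)^\kappa\le\delta\quad\text{for all }x\in\Sigma,\ 0<r\le R.\tag{4.1}
$$

*Then $\Sigma=\Psi(\Sigma_0)$, where $\Sigma_0$ is a smooth closed submanifold and $\Psi$ is a $(1+C\delta)$-bi-Lipschitz homeomorphism of $\mathbb R^n$ with $|\Psi-\mathrm{id}|\le C\delta R$. In each ball $B(x,R/5)$, $x\in\Sigma$, the manifold $\Sigma_0$ is the graph of a function $u$ with $|Du|+R|D^2u|\le C\delta$.*

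We assume (4.1) for the rest of the section, with $\delta_0$ small. Set

$$
r_k=2^{-k}R/40,\qquad a_k(x)=\beta(x,40r_k)\le\delta .
$$

When working at scale $r_k$, we write $f=\mathcal O(a)$ if $f$ is smooth and $|D^jf|\le C_j\,a\,r_k^{1-j}$ for all $j\ge0$.

### 4.1 Smooth approximations

**Lemma 4.2 (Frames).** *For $x\in\Sigma$ and $r\le R$ there are balls $B_0,\dots,B_m\subset B(x,r)$ of radius $cr$, centred on $\Sigma$, with the following property. For all $y_i\in\Sigma\cap B_i$,*

$$|y_1-y_0|\ge r/4,\qquad |(y_1-y_0)\wedge\dots\wedge(y_m-y_0)|\ge cr^m,$$

*and for every plane $P'$,*

$$
\sup_{P(x,r)\cap B(x,r)}\operatorname{dist}(\cdot,P')\le C\max_i\operatorname{dist}(y_i,P')+Cr\beta(x,r).\tag{4.2}
$$

*Proof.* Let $e_1,\dots,e_m$ be orthonormal directions of a plane that realizes $\theta(x,r)$. Take $x$ as the centre of $B_0$, and points of $\Sigma$ within $\delta r$ of $x+\frac r2e_i$ as the other centres. Put $P=P(x,r)$.

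Both the points $y_i$ and their projections $\pi_Py_i$ lie within $(c+2\delta)r$ of the vertices $x$, $x+\frac r2e_i$. This gives the two lower bounds. It also shows that each point of $P\cap B(x,r)$ is an affine combination of the $\pi_Py_i$ with bounded coefficients. Applying the affine map $\mathrm{id}-\pi_{P'}$ gives (4.2). ∎

We use two consequences of (4.2). First, taking for $P'$ a plane that realizes $\theta(x,r)$ gives

$$P(x,r)\cap B(x,r)\subset U_{C\delta r}(\Sigma).$$

Second, let $x'\in\Sigma$, $B(x',r')\subset B(x,r)$ and $r'\ge r/100$. Since the two planes have the same dimension, (4.2) and (2.1) give

$$
|\pi_{P(x',r')}-\pi_{P(x,r)}|\le Cr\beta(x,r)\quad\text{on }B(x,r).\tag{4.3}
$$

The next construction is standard; compare [8].

**Lemma 4.3.** *There are smooth closed submanifolds $\Sigma_k$, at Hausdorff distance at most $C\delta r_k$ from $\Sigma$, with the following property. Let $x\in\Sigma$, $P=P(x,20r_k)$ and $a=\beta(x,20r_k)$. Inside $B(x,9r_k)$, each of $\Sigma_k$ and $\Sigma_{k+1}$ is the graph over $P$ of a function $u=\mathcal O(a)$.*

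*Proof.* Put $r=r_k$. Let $\{x_i\}$ be a maximal $r$-separated subset of $\Sigma$. Choose smooth functions $\zeta_i\ge0$, supported in $B(x_i,4r)$, with $|D^j\zeta_i|\le C_jr^{-j}$ and $\sum\zeta_i=1$ on $U_{2r}(\Sigma)$. With $\pi_i=\pi_{P(x_i,r)}$, define

$$
g=\sum\zeta_i\,(\mathrm{id}-\pi_i),\qquad G=\sum\zeta_i\,(I-D\pi_i).
$$

Let $Q=I-D\pi_P$. By (4.3), on $B(x,10r)\cap U_{2r}(\Sigma)$ we have

$$g=\mathrm{id}-\pi_P+\mathcal O(a),\qquad r(G-Q)=\mathcal O(a).$$

So the symmetric matrix $G$ has $q$ eigenvalues near $1$ and $m$ eigenvalues near $0$. The spectral projection $H$ belonging to the former satisfies $r(H-Q)=\mathcal O(a)$. Define

$$
\Sigma_k=\{y\in U_{2r}(\Sigma):H(y)g(y)=0\}.
$$

Since $Q$ is injective on the range of $H$, the equation is equivalent on $B(x,10r)\cap U_{2r}(\Sigma)$ to $QHg=0$. There $QHg=\mathrm{id}-\pi_P+\mathcal O(a)$, and this region contains $B(x,10r)\cap U_r(P)$. The implicit function theorem gives the graph representation, and with it the distance bound. The same computation, with the same $P$, applies to $\Sigma_{k+1}$. ∎

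### 4.2 One step, isometric at prescribed points

**Lemma 4.4.** *For every $r_k/2$-separated set $Z\subset\Sigma_{k+1}$ there is a diffeomorphism $\phi_k$ of $\mathbb R^n$ such that*

*(i) $\phi_k(\Sigma_{k+1})=\Sigma_k$, and $\phi_k=\mathrm{id}$ outside $U_{r_k}(\Sigma)$;*

*(ii) $\phi_k=\mathrm{id}+\mathcal O(a_k(x))$ on $B(x,2r_k)$, for every $x\in\Sigma$;*

*(iii) $D\phi_k(z)$ is orthogonal for every $z\in Z$.*

*Proof.* Put $r=r_k$, and let $x,P,a$ be as in Lemma 4.3.

**Step 1. A map without (iii).** By that lemma and the implicit function theorem, the nearest point projections $\Pi_k,\Pi_{k+1}$ onto $\Sigma_k,\Sigma_{k+1}$ are well defined on $B(x,4r)$. There they equal $\pi_P+\mathcal O(a)$. Take a cutoff $\chi$ with $\chi=1$ on $U_{r/2}(\Sigma)$, support in $U_r(\Sigma)$, and $|D^j\chi|\le C_jr^{-j}$. Put

$$
\phi=\mathrm{id}+\chi\cdot(\Pi_k\circ\Pi_{k+1}-\Pi_{k+1}).
$$

Then $\phi=\mathrm{id}+\mathcal O(a)$ on $B(x,3r)$. In particular $|D\phi-I|\le C\delta$ everywhere, so $\phi$ is a diffeomorphism. The set $\phi(\Sigma_{k+1})$ is open and closed in $\Sigma_k$ and meets each of the connected graph patches. It therefore equals $\Sigma_k$.

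**Step 2. The correction.** Fix $z\in Z$, and let $x\in\Sigma$ be nearest to $z$. Apply the Gram–Schmidt process in an orthonormal basis whose first $m$ vectors span $T_z\Sigma_{k+1}$. This gives $D\phi(z)=OS$, where $O$ is orthogonal, $S$ preserves $T_z\Sigma_{k+1}$, and $|S-I|\le Ca$.

Let $u$ be the graph function of $\Sigma_{k+1}$. The map $h(y)=y-u(\pi_Py)$ equals $\mathrm{id}+\mathcal O(a)$ and straightens $\Sigma_{k+1}$ to $P$ near $z$. The linear map $L=Dh(z)S^{-1}Dh(z)^{-1}$ preserves the direction space of $P$. Take a cutoff $\zeta$ at scale $r$, equal to $1$ near $h(z)$ and supported in $B(h(z),r/8)$. Put

$$
\ell(y)=y+\zeta(y)(L-I)(y-h(z)),\qquad\sigma_z=h^{-1}\circ\ell\circ h .
$$

Then $\ell(P)=P$. Extended by the identity outside $B(z,r/5)$, the map $\sigma_z=\mathrm{id}+\mathcal O(a)$ is a diffeomorphism that preserves $\Sigma_{k+1}$. It fixes $z$, and $D\sigma_z(z)=S^{-1}$.

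The balls $B(z,r/5)$ are disjoint. Let $\phi_k$ be $\phi$ precomposed with all the $\sigma_z$. Properties (i) and (iii) hold by construction. For (ii), let $x'\in\Sigma$. If $B(z,r/5)$ meets $B(x',2r)$, then $|x-x'|\le3r$, and (2.1) gives $a\le4a_k(x')$. ∎

### 4.3 Proof of Theorem 4.1

Fix a large integer $K$. We build maps from $\Sigma_K$ to $\Sigma_0$, going from fine scales to coarse ones, with distortion bounded independently of $K$.

**Step 1. Heavy points.** For $0\le k\le j\le K$, call $x\in\Sigma$ *$(k,j)$-heavy* if

$$
\nu(B(x,r_j))>\tfrac12\,\nu(B(x,2r_k)).
$$

The set of such points grows as $j$ decreases. For $j=K,K-1,\dots,k$ in turn, extend the set chosen so far to a maximal $r_k$-separated set of $(k,j)$-heavy points. Call the final set $W_k$. We claim that

$$
x\text{ is }(k,j)\text{-heavy}\quad\Longrightarrow\quad\operatorname{dist}(x,W_k)\le2r_j.\tag{4.4}
$$

By maximality there is a $(k,j)$-heavy $w\in W_k$ with $|x-w|\le r_k$. The balls $B(x,r_j)$ and $B(w,r_j)$ lie in both $B(x,2r_k)$ and $B(w,2r_k)$. The sum of their $\nu$-values exceeds the mean of the $\nu$-values of the two larger balls. By superadditivity they cannot be disjoint, which proves (4.4).

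**Step 2. The maps.** For each $w\in\Sigma$ choose $w'\in\Sigma_K$ with $|w-w'|\le C\delta r_K$. Put $\Phi_K=\mathrm{id}$. For $k=K-1,\dots,0$, apply Lemma 4.4 with

$$
Z=Z_k:=\{\Phi_{k+1}(w'):w\in W_k\}\subset\Sigma_{k+1},
$$

and set $\Phi_k=\phi_k\circ\Phi_{k+1}$. Summing Lemma 4.4(ii) gives $|\Phi_k-\mathrm{id}|\le C\delta r_k$. In particular, $Z_k$ is $r_k/2$-separated at each stage, as required.

Suppose that $k\le j\le K$ and $|y-y'|\le3r_j$. Then $|\Phi_jy-\Phi_jy'|\le4r_j$. Each $\phi_i$ is $\sqrt2$-Lipschitz, so

$$
|\Phi_ky-\Phi_ky'|\le4\cdot2^{-(j-k)/2}\,r_k.\tag{4.5}
$$

**Step 3. The total distortion.** Fix $y\in\mathbb R^n$. Let $e_k$ be the distance, in operator norm, from $D\phi_k(\Phi_{k+1}y)$ to the orthogonal group. We claim that

$$
\sum_{k<K}e_k\le C\delta.\tag{4.6}
$$

Let $x\in\Sigma$ be nearest to $y$, and put $d=|x-y|$ and $\nu_k=\nu(B(x,800r_k))$. If $d>\frac32r_k$, then $e_k=0$ by Lemma 4.4(i). Otherwise $\Phi_{k+1}y\in B(x,2r_k)$, and (4.1) gives $e_k\le Ca_k(x)\le C\nu_k^\kappa$. So only indices in the sets

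$$
I_l=\big\{k<K:\ d\le\tfrac32r_k,\ \ 2^{-l-1}\nu_0<\nu_k\le2^{-l}\nu_0\big\},\qquad l=0,1,2,\dots,
$$

contribute to (4.6).

Fix $l$ with $I_l\ne\emptyset$, and put $b=\max I_l$ and $j=b-10$. Let $k\in I_l$ with $k<j$. Since $r_j\ge800r_b$,

$$
\nu(B(x,r_j))\ge\nu_b>\tfrac12\nu_k\ge\tfrac12\nu(B(x,2r_k)).
$$

Thus $x$ is $(k,j)$-heavy, and (4.4) gives $w\in W_k$ with $|x-w|\le2r_j$. It follows that

$$|y-w'|\le\tfrac32r_b+2r_j+C\delta r_K\le3r_j.$$

The points $\Phi_{k+1}y$ and $z=\Phi_{k+1}w'\in Z_k$ lie in $B(x,2r_k)$, and $D\phi_k(z)$ is orthogonal. The bound on $D^2\phi_k$ and (4.5) now give

$$
e_k\le\frac{Ca_k(x)}{r_k}\,|\Phi_{k+1}y-z|\le C\,(2^{-l}\nu_0)^\kappa\,2^{-(b-k)/2}.
$$

The resulting bound also holds for the indices $k\in I_l$ with $j\le k\le b$, because $e_k\le C\nu_k^\kappa$. Summing over $k\in I_l$ and then over $l$ gives $\sum e_k\le C\nu_0^\kappa\le C\delta$. This is (4.6).

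Every point of $\mathbb R^n$ has the form $\Phi_{k'+1}y$. So (4.6) and the chain rule show that all compositions $\phi_k\circ\dots\circ\phi_{k'}$, $k\le k'<K$, are $(1+C\delta)$-bi-Lipschitz.

**Step 4. The limit.** The maps $\phi_k$ depend on $K$, but their bounds do not. By the Arzelà–Ascoli theorem and a diagonal argument, every $\phi_k$ converges smoothly along one sequence $K\to\infty$. The limits, again denoted by $\phi_k$, satisfy (i) and (ii) of Lemma 4.4 and the bi-Lipschitz bound of Step 3. Put

$$
\psi_k=\phi_k^{-1},\qquad\Psi_0=\mathrm{id},\qquad\Psi_k=\psi_{k-1}\circ\dots\circ\psi_0 .
$$

The $\Psi_k$ converge uniformly to a $(1+C\delta)$-bi-Lipschitz map $\Psi$, and $|\Psi-\Psi_k|\le C\delta r_k$. The image of $\Psi$ is closed, and open by invariance of domain, so it is $\mathbb R^n$. Since $\Psi_k(\Sigma_0)=\Sigma_k$, we get $\Psi(\Sigma_0)=\Sigma$. The graph representation of $\Sigma_0$ is given by Lemma 4.3. ∎

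For later use we record that

$$
|D\psi_k-I|+r_k|D^2\psi_k|\le Ca_k(x)\quad\text{on }B(x,r_k),\ x\in\Sigma.\tag{4.7}
$$

## 5 The energy space

### 5.1 Proof of Theorem 1.2

Suppose first that, besides (1.1), every ball $B(x,R)$ with $x\in\Sigma$ lies in an open set in which $\Sigma$ has no holes. By compactness, both conditions hold for small $R$. The function

$$
\nu(B)=C_1^{1/\kappa}R^{p-p_*}\mathcal M_p(\Sigma\cap B)
$$

is superadditive. For $r\le R':=R/20$, Theorem 3.1 gives

$$
\theta(x,r)\le C_1\mathcal E(x,20r)^\kappa\le\nu(B(x,20r))^\kappa\le C_1\varepsilon^\kappa .
$$

If $\varepsilon_0$ is small, Theorem 4.1, with $R'$ in place of $R$, yields the conclusion.

In particular $\Sigma$ is a closed manifold. By Example 2.2 it has no holes in $\mathbb R^n$. The extra condition on $R$ is therefore automatic, and the argument applies to every $R$ that satisfies (1.1). ∎

### 5.2 Proof of Theorem 1.1: (a) implies (b)

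Fix $R$ as in (1.1) with $\varepsilon=\varepsilon_0$. We keep the notation of Section 4, applied with $R'=R/20$. By Theorem 1.2, $\mu$ is finite and

$$
cr^m\le\mu(B(x,r))\le Cr^m\quad\text{for }x\in\Sigma,\ r\le R.
$$

Note that $0<s<1$ and $sp=p-p_*+m$.

**Lemma 5.1.** *The function $b(r)=\int\beta(x,r)^p\,d\mu(x)$ satisfies*

$$
\int_0^{R'/2}b(r)\,\frac{dr}{r^{1+sp}}\le C\mathcal M_p(\Sigma).
$$

*Proof.* For $x\in\Sigma$ and $r\le R'$, let $e(x,r)$ be $r^{p-p_*}$ times the integral of $\mathcal K^p$ over the simplices with vertices in $\Sigma\cap B(x,r)$ and diameter at least $r/4$. Put $E(r)=\int e(x,r)\,d\mu(x)$. By Fubini's theorem,

$$
E(r)\le Cr^{sp}\int_{\{r/4\le\operatorname{diam}T\le2r\}}\mathcal K^p\,d\mu^{m+2},
$$

and therefore

$$
\int_0^{R'}E(r)\,\frac{dr}{r^{1+sp}}\le C\mathcal M_p(\Sigma).\tag{5.1}
$$

We first select a plane, as in [14]. Averaging over the balls of Lemma 4.2 gives points $y_i\in\Sigma\cap B_i$ with

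$$\int_{B(x,r)}\mathcal K(y_0,\dots,y_m,z)^p\,d\mu(z)\le Cr^{m-p}e(x,r).$$

By (2.2), the plane $P$ through these points satisfies

$$
\int_{B(x,r)}\operatorname{dist}(z,P)^p\,d\mu(z)\le Cr^{m+p}e(x,r).
$$

Now let $0<\lambda\le1/8$ and $y\in\Sigma\cap B(x,r/2)$. Apply Lemma 4.2 to $B(y,\lambda r)$. Each of its $m+1$ balls contains a point $z\in\Sigma$ with $\operatorname{dist}(z,P)^p\le C\lambda^{-m}r^pe(x,r)$. So (4.2) gives

$$
\operatorname{dist}(y,P)^p\le C\lambda^{-m}r^pe(x,r)+C(\lambda r)^p\beta(y,\lambda r)^p .
$$

By (2.1), $\beta(y,\lambda r)\le4\beta(z,2\lambda r)$ for every $z\in\Sigma\cap B(y,\lambda r)$. Average over these $z$ and take the supremum over $y$. This yields

$$
\beta(x,r/2)^p\le C\lambda^{-m}e(x,r)+C\lambda^{p-m}r^{-m}\int_{B(x,r)}\beta(z,2\lambda r)^p\,d\mu(z).
$$

Integrate in $x$. Since $p>m$, we can fix $\lambda$ so small that, with $t=4\lambda<1$,

$$
b(r)\le CE(2r)+\tfrac12\,b(tr)\quad\text{for }r\le R'/2 .
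$$

As $b$ is bounded, iteration gives $b(r)\le C\sum_{i\ge0}2^{-i}E(2t^ir)$. The lemma follows from (5.1) and a change of variables in each term. ∎

Put $\alpha_k=\|a_k\|_{L^p(\mu)}$. By Lemma 5.1 and (2.1),

$$
\sum_k(r_k^{-s}\alpha_k)^p<\infty.\tag{5.2}
$$

Let $h:\mathbb D\to\Sigma_0$ be a graph parametrization from Lemma 4.3, over a ball of radius $r_0$. Put $F=\Psi\circ h$ and $F_k=\Psi_k\circ h$. The maps $F$ are bi-Lipschitz, and their images form an open cover of $\Sigma$. It remains to show that $[DF]_{s,p}<\infty$. In the rest of this proof constants may depend on $R$.

For $\xi\in\mathbb D$ we have $F_i(\xi)\in B(F(\xi),r_i)$, so (4.7) applies with $x=F(\xi)$. All compositions of consecutive maps $\psi_i$ are uniformly Lipschitz. The chain rule therefore gives

$$
|DF_{k+1}-DF_k|\le C\,a_k\circ F,\qquad|D^2F_k|\le C+C\sum_{i<k}\frac{a_i\circ F}{r_i}.
$$

Also $\|a_i\circ F\|_{L^p(\mathbb D)}\le C\alpha_i$. In particular $DF_k\to DF$ in $L^p$. For $|v|\le r_k$, splitting $DF=DF_k+(DF-DF_k)$ gives

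$$
\begin{aligned}
r_k^{-s}\|DF(\cdot+v)-DF\|_{L^p(\mathbb D\cap(\mathbb D-v))}
&\le Cr_k^{1-s}+Cr_k^{-s}\sum_i\min\{1,r_k/r_i\}\,\alpha_i\\
&\le Cr_k^{1-s}+C\sum_i2^{-\min\{s,1-s\}|i-k|}\,r_i^{-s}\alpha_i .
\end{aligned}
$$

By (5.2) and Young's inequality, the right-hand side is $p$-summable in $k$. Hence $[DF]_{s,p}<\infty$. ∎

### 5.3 Proof of Theorem 1.1: (b) implies (a)

We follow the idea of [3]. Constants may now depend on $\Sigma$. The set $\Sigma$ is a closed manifold, so it belongs to $\mathscr A$. The measure $\mu$ is finite and satisfies $\mu(B(x,r))\le Cr^m$.

Simplices whose diameter is bounded below contribute a finite amount to the energy. By compactness it suffices to treat small simplices with $x_0=F(\xi)$, where $F$ is one chart and $\xi$ ranges over a ball $\mathbb D'\Subset\mathbb D$.

Let $r/2\le\operatorname{diam}T\le r$ with $r$ small. Then all vertices lie in $F(B(\xi,Lr))$, where $L$ is the bi-Lipschitz constant of $F$. Put

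$$
\omega(\xi,r)^p=r^{-2m}\int_{B(\xi,Lr)}\int_{B(\xi,Lr)}|DF(\xi')-DF(\xi'')|^p\,d\xi'\,d\xi'' .
$$

Since $p>m$, Morrey's inequality shows that on $B(\xi,Lr)$ the map $F$ is within $Cr\,\omega(\xi,r)$ of an affine map. By (2.2), $\mathcal K(T)\le C\omega(\xi,r)/r$. These simplices therefore contribute at most

$$
Cr^{m(m+1)-p}\int_{\mathbb D'}\omega(\xi,r)^p\,d\xi\le Cr^{-m-sp}\iint_{|\xi'-\xi''|\le2Lr}|DF(\xi')-DF(\xi'')|^p\,d\xi'\,d\xi''.
$$

The sum over dyadic $r$ is at most $C[DF]_{s,p}^p$. ∎

## 6 Sets and sequences of bounded scale-invariant energy

In this section $p=p_*$. By Theorem 1.1 and Example 2.2, sets in $\mathscr A$ of finite energy have no holes in $\mathbb R^n$. So Theorem 3.1 applies to them with $\Omega=\mathbb R^n$.

**Proof of Theorem 1.3.** If $E\le\varepsilon_1$, then (3.1) gives $\theta(x,r)\le1/10$ for all $r>0$. This is impossible for a bounded set, so $E>\varepsilon_1$.

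Let $J=\lceil2E/\varepsilon_1\rceil\le3E/\varepsilon_1$. The set $\Sigma$ is connected and contains a point at distance at least $r/2$ from $x$. So it contains points $x_i$ with $|x_i-x|=ir/(2J)$ for $0\le i<J$. The balls $B(x_i,r/(5J))$ are disjoint and lie in $B(x,r)$. By superadditivity, at least $J/2$ of them carry energy at most $\varepsilon_1$. By (3.1), each of these has measure at least $c(r/J)^m$. Hence $\mu(B(x,r))\ge cJ^{1-m}r^m$. ∎

**Proof of Theorem 1.4.** Let $\mu_j$ and $\Lambda_j$ be the area measure of $\Sigma_j$ and its energy measure from Section 2.3. Pass to a subsequence along which the energies converge to their lower limit, $\Sigma_j\to\Sigma$ in Hausdorff distance, and $\Lambda_j$ converges weakly to a finite measure $\Lambda_\infty$. The set $\Sigma$ is connected and has diameter $1$.

Let $\Sigma^*$ be the set of points of $\Sigma$ that are not atoms of $\Lambda_\infty$. Its complement in $\Sigma$ is countable. Since $\Sigma$ is a nondegenerate continuum, $\Sigma^*$ is dense in $\Sigma$.

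**Step 1. The limit has no holes.** Let $x\in\Sigma^*$, $0<\varepsilon\le\varepsilon_1$ and $\delta=C_1\varepsilon^\kappa$. Choose $x_j\in\Sigma_j$ with $x_j\to x$. For all small $r$ we have $\Lambda_\infty(B(x,21r))<\varepsilon$. Theorem 3.1 then applies to $\Sigma_j$ in $B(x_j,20r)$ for large $j$. It gives

$$
\mu_j\big(B(x,(1+2\delta)r)\big)\ge\omega_mr^m.\tag{6.1}
$$

It also gives round $(q-1)$-spheres $S^j$ of radius $2\delta r$ about $x_j$ that do not bound in $\mathbb R^n\setminus\Sigma_j$ and have distance at least $\delta r$ from $\Sigma_j$.

A subsequence of these spheres converges to a sphere $S$ that misses $\Sigma$. A chain in $\mathbb R^n\setminus\Sigma$ with boundary $S$ would miss $\Sigma_j$ for large $j$, and then $S^j$ would bound in $\mathbb R^n\setminus\Sigma_j$. So $S$ does not bound in $\mathbb R^n\setminus\Sigma$. As $r$ is arbitrarily small and $\Sigma^*$ is dense, $\Sigma$ has no holes in $\mathbb R^n$.

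**Step 2. The areas are bounded.** By Alexander duality, every $(q-1)$-cycle bounds in the complement of a compact subset of a plane. So, by Step 1, neither $\Sigma$ nor $\Sigma^*$ lies in a plane.

For each $y\in\mathbb R^n$ we can therefore choose $z_1,\dots,z_{m+1}\in\Sigma^*$ that span a nondegenerate simplex with $y$. On a product of small balls about these $m+2$ points, $\mathcal K$ has a positive lower bound. By (6.1), the $\mu_j$-measures of the balls about the $z_i$ stay bounded away from zero. The energy bound then bounds the $\mu_j$-measure of the ball about $y$. Covering $B(0,1)$ by finitely many such balls, we see that the $\mu_j$ have bounded mass. We may assume that they converge weakly to a measure $\mu_\infty$.

**Step 3. Lower semicontinuity.** Passing to the limit in (6.1), with $\varepsilon$ arbitrarily small, gives

$$\liminf_{r\to0}\frac{\mu_\infty(B(x,r))}{\omega_mr^m}\ge1\quad\text{for all }x\in\Sigma^*.$$

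A Radon measure with upper $m$-density at least $1$ on a Borel set dominates $\mathcal H^m$ on that set [2, Theorem 2.56]. Since $\Sigma\setminus\Sigma^*$ is countable, $\mu\le\mu_\infty$. As $\mathcal K$ is nonnegative and lower semicontinuous,

$$
\mathcal M_{p_*}(\Sigma)\le\int\mathcal K^{p_*}\,d\mu_\infty^{m+2}\le\liminf_j\mathcal M_{p_*}(\Sigma_j).
$$

**Step 4. A minimizer.** By Theorem 1.1, spheres have finite energy, and a minimizing sequence may be taken to consist of closed manifolds. Replace each manifold by one of its components, and normalize it by a translation and a dilation. This does not increase the energy. The limit found above is a minimizer, and Theorem 1.1 applies to it. ∎

## Appendix A. Sharpness

All three examples lie in $\mathbb R^{m+1}\subset\mathbb R^n$. They belong to $\mathscr A$ by Example 2.2.

**Example A.1 (Below $p_*$ there are singularities).** Let $\Sigma$ be the union of two topological spheres that meet only at the origin. Assume that $\Sigma$ is smooth elsewhere and agrees near the origin with the double cone $\{(\xi,t)\in\mathbb R^m\times\mathbb R:|\xi|=|t|\}$. It is not a manifold.

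Consider the simplices with $\rho/2\le\max_i|x_i|\le\rho$. They have measure at most $C\rho^{p_*}$. On them $\mathcal K\le C/\rho$. This is clear if $\operatorname{diam}T\ge c\rho$, and otherwise it follows from (2.2) applied to a tangent plane. Summing over dyadic $\rho$ gives $\mathcal M_p(\Sigma)<\infty$ for all $0<p<p_*$.

**Example A.2 (At $p_*$ a tangent plane may fail to exist).** Let $O(t)$ be the rotation by the angle $t$ in the $(e_1,e_{m+1})$-plane. Let $\vartheta$ be smooth on $(0,\infty)$, zero for large $\rho$, and equal to $\sqrt{\log(1/\rho)}$ for small $\rho$. The map $G(y)=O(\vartheta(|y|))y$ is bi-Lipschitz. Let $\Sigma$ be the image under $G$ of a smooth closed hypersurface that agrees with $\mathbb R^m\times\{0\}$ near the origin.

Put $\ell(\rho)=(\log(1/\rho))^{-1/2}$. For small $\rho$,

$$
|D^2G(y)|\le C\ell(\rho)/\rho\ \text{ if }\rho/4\le|y|\le2\rho,\qquad|G(y)-O(\vartheta(\rho))y|\le C\rho\,\ell(\rho)\ \text{ if }|y|\le\rho .
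$$

As in Example A.1, this gives $\mathcal K\le C\ell(\rho)/\rho$ when $\rho/2\le\max_i|x_i|\le\rho$. Hence

$$\mathcal M_{p_*}(\Sigma)\le C+C\sum_{k\ge1}k^{-p_*/2}<\infty,$$

because $p_*\ge3$. Every plane $O(t)(\mathbb R^m\times\{0\})$ occurs as a blow-up of $\Sigma$ at the origin, so there is no tangent plane there.

Moreover, apply (2.2) to the images under $G$ of $0,\rho e_1/2,\rho e_1,\dots,\rho e_m$. This shows that $\beta(0,\rho)\ge c\,\ell(\rho)$, so $\int_0\beta(0,\rho)^2\,d\rho/\rho=\infty$.

**Example A.3 (The exponent in Theorem 1.3).** Let $\Sigma$ be the boundary in $\mathbb R^{m+1}$ of the unit neighbourhood of a segment of length $L\ge1$. Then $\mathcal H^m(\Sigma)\le CL$ and $\operatorname{diam}\Sigma\ge L$. By (2.2), $\mathcal K(T)\le C\min\{1,(\operatorname{diam}T)^{-2}\}$. For $k\ge0$, the simplices of diameter at most $2^k$ have measure at most $CL2^{k(m+1)}$. Since $2p_*>m+1$, we get $\mathcal M_{p_*}(\Sigma)\le CL$. Thus

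$$
\mathcal M_{p_*}(\Sigma)^{m-1}\,\mathcal H^m(\Sigma)\le C(\operatorname{diam}\Sigma)^m
$$

for all $L\ge1$. As $L\to\infty$, these tubes attain the bound of Theorem 1.3 up to a constant factor.
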